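# Infinitely many brake orbits in non-contractible potential wells

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every compact potential well of a classical mechanical system contains a brake orbit (Bolotin; reproved by Irie using wrapped Floer homology). We show that a non-contractible well whose brake orbits are nondegenerate contains infinitely many. If the iterates are also nondegenerate, every well of dimension $n$ contains at least $n$, and we give a formula for their number when it is finite. For a generic potential and $n\ge2$, every well contains infinitely many. No convexity, symmetry or index condition is assumed.

## 1. Introduction

Let $N$ be a Riemannian $n$-manifold and $V\in C^\infty(N)$. We study solutions of $\nabla_t\dot\gamma=-\nabla V$ of a fixed energy $\frac12|\dot\gamma|^2+V$, which we normalize to $0$. A *well* is a compact component $K$ of $\{V\le0\}$ such that $\partial K=K\cap\{V=0\}$ is nonempty and contains no critical point of $V$.

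A *chord* is a zero-energy solution $\gamma:[0,\tau]\to K$, $\tau>0$, which is at rest at both ends. It lies on a *brake orbit* $x$: a periodic motion between two distinct *brake points* $P,P'\in\partial K$. Brake orbits are counted by their images. The chords on $x$ are $x_P^k$ and $x_{P'}^k$, $k\ge1$. They start at the indicated point and pass $k$ times from one end to the other.

A chord is *degenerate* if the linearized equation has a solution $\eta\neq0$ with
$$\eta(0)\in T\partial K,\qquad \nabla_t\eta(0)=0,\qquad \nabla_t\eta(\tau)\perp\partial K .$$
This is the usual notion for Reeb chords. We call $x$ *nondegenerate* if $x_P^1$ is, and *strongly nondegenerate* if all its chords are. The first condition holds if $1$ is not an eigenvalue of the linearized Poincaré map. The second holds if no root of unity is an eigenvalue.

### Previous results

* **Arbitrary wells.** Bolotin [Bo] proved that there is a brake orbit. Irie [Ir] deduced this from his theorem that the wrapped Floer homology of $K$ vanishes. Bolotin and Kozlov [BK] bounded the number from below by the rank of $\pi_1(K/\partial K)$.
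* **Annuli and discs.** Giambò, Giannoni and Piccione found two brake orbits in these cases [GGP1, GGP2]. In [GGP3] they announce a proof of Seifert's conjecture [Se] that a disc contains $n$.
* **Convexity and symmetry.** C. Liu and Zhang [LZ] found $n$ brake orbits on convex, centrally symmetric energy levels. P. Liu and Xie [LX], following [KKK], found $n$ on centrally symmetric star-shaped levels, assuming strong nondegeneracy and real dynamical convexity. Frauenfelder and Kang [FK] found two or infinitely many on dynamically convex three-spheres.

For closed Reeb orbits, the corresponding results on flows with finitely many orbits [CGG1, CGG2] concern dynamically convex spheres.

### New results

**Theorem A.** *If a well is not contractible and its brake orbits are nondegenerate, then it contains infinitely many brake orbits.*

Put $h(x)=|\operatorname{ind}x_P^2-\operatorname{ind}x_{P'}^2|$, where $\operatorname{ind}$ is the Morse index defined in §2.

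**Theorem B.** *If a well contains only finitely many brake orbits $x_1,\dots,x_r$, all strongly nondegenerate, then*
$$r=n+\sum_{i=1}^r h(x_i)\ \ge\ n .$$
*If none of their linearized Poincaré maps has a negative real eigenvalue, then $r=n$.*

**Theorem C.** *Let $N$ be closed and $n\ge2$. For $V$ in a residual subset of $C^\infty(N)$, every well contains infinitely many brake orbits.*

A harmonic oscillator with pairwise incommensurable frequencies has exactly $n$ brake orbits, all strongly nondegenerate. So the topological hypothesis in Theorem A cannot be dropped, and Theorem B is sharp. For discs, the inequality $r\ge n$ is a case of the statement announced in [GGP3], which we do not use. To my knowledge the other assertions are new for general wells. I have not removed the nondegeneracy hypotheses, which Bolotin's existence theorem does not need.

### Method

We use a Morse-theoretic counterpart $W_a$ of wrapped Floer cohomology below action $a$. It carries a product modelled on that of Goresky and Hingston [GH]. The combination of uniform vanishing, the Smith inequality and index recurrence follows Çineli, Ginzburg and Gürel [CGG1], who build on [Sh] and [LoZ].

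There are two new ingredients. An index estimate valid for all classical systems (Lemma 8) replaces dynamical convexity. Smith theory is applied to a multiplication map, rather than to a group (Proposition 7). This carries periodicity from very large action down to action near zero, where it constrains the topology of $K$.

## 2. The variational setting

Replace $N$ by the double of $K$, extending the metric and $V$ so that $V>0$ off $K$. Then $N$ is closed and retracts onto $K$. On $\Omega=H^1([0,1],N)$ put
$$E(z)=\tfrac12\int_0^1|z'|^2,\qquad U(z)=-\int_0^1V(z),\qquad J=2\sqrt{\max(EU,0)} .$$
The action of $z$, traversed in time $\tau$, is $A(z,\tau)=E/\tau+\tau U$. Where $J>0$ we have $J=\min_\tau A$, with a nondegenerate minimum at $\tau=\sqrt{E/U}$. Hence the critical points of $J$ at positive levels are the chords. On any segment of a chord, $J=\int|\dot\gamma|^2dt$.

Let $\operatorname{ind}$ denote the Morse index of $J$, and $\overline{\operatorname{ind}}$ the index plus the nullity. Both are finite, and they agree with those of $A$. For $a>0$ put $\Omega^a=\{J<a\}$, and put $\Omega^-=\{U<0\}$. We identify $N$ with the constant paths, so $N\subset\Omega$ is a homotopy equivalence.

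**Lemma 1.** *In the complete metric $(1+E)^{-1}\langle\cdot,\cdot\rangle_{H^1}$, the function $EU$ satisfies the Palais–Smale condition at each level $c\ge0$. Its critical set at level $0$ is $N$.*

*Proof.* The metric is complete because $\log(1+E)$ is Lipschitz for it. Let $z_m$ be a Palais–Smale sequence.

Suppose $c=0$. The fields $\nabla V\circ z_m$ are bounded in this metric, and
$$d(EU)(\nabla V)=O(|EU|)-E\int|\nabla V|^2 .$$
So $E\int|\nabla V|^2\to0$, and the oscillation of $V\circ z_m$ tends to $0$. If $E$ stayed away from $0$ along a subsequence, then $U\to0$, so $V\circ z_m\to0$ uniformly. Then $|\nabla V|$ would be bounded below along $z_m$, a contradiction. Thus $E\to0$, and a subsequence converges to a constant path.

Suppose $c>0$. Put $\tau_m=\sqrt{E/U}$, which is bounded away from $0$, and $\gamma_m(t)=z_m(t/\tau_m)$. Then $\gamma_m$ has mean energy zero, $\int|\dot\gamma_m|^2$ is bounded, and
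$$\Big|\int_0^{\tau_m}\langle\dot\gamma_m,\nabla_t\xi\rangle-dV(\xi)\Big|\le o(1)\big(\|\xi\|_\infty+\|\nabla_t\xi\|_{L^2}\big).$$
Embed $N$ isometrically in Euclidean space. Suppose time translates of $\gamma_m$ converge weakly in $H^1_{\rm loc}$ to $\gamma$. Testing with a cutoff times the tangential part of $\gamma_m-\gamma$ shows that they converge strongly, and then $\gamma$ is a solution. So it suffices to bound $\tau_m$.

If $\tau_m\to\infty$, divide $[0,\tau_m]$ into equal intervals of length between $1$ and $2$. By the intermediate value theorem, some interval of that length has mean energy zero. Taking a limit around these intervals gives a zero-energy solution on a half-line with $\int|\dot\gamma|^2<\infty$. This is impossible, because the energy level is compact and contains no equilibrium. ∎

The next lemma is the Morse-theoretic, uniform version of Irie's vanishing theorem.

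**Lemma 2.** *There is $C>0$ such that, for all $a>0$, every map of a compact pair $(X,Y)\to(\Omega^a,\Omega^-)$ is homotopic in $(\Omega^{a+C},\Omega^-)$ to a map into $\Omega^-$.*

*Proof.* Fix $q_*$ with $V(q_*)>0$. Cover $N$ by finitely many balls $O_j$. Choose paths $\pi_j(q,\cdot):[0,1]\to N$ from $q\in O_j$ to $q_*$, depending smoothly on $q$. Choose cutoffs $\chi_j:N\to[0,1]$ supported in $O_j$, and a partition of unity $\psi_j$ with $\chi_j=1$ on $\operatorname{supp}\psi_j$.

For $s\in[0,1]$ define a *tail* at $q$ as follows: for each $j$ in turn, follow $\pi_j(q,\cdot)$ up to time $s\chi_j(q)$ and return. All tails have action less than some $C$. When $s=1$, we may also wait at $q_*$ for time $R\psi_j(q)$ during the $j$th excursion. This lowers the action by $RV(q_*)$.

Since $A$ is convex in $\tau$, a partition of unity gives a continuous duration $\tau$ on $X$ with $A<a$ on $X$ and $A<-C$ on $Y$. Append the tails, increasing first $s$ from $0$ to $1$, and then $R$ from $0$ to a large value. Throughout, $A<a+C$ on $X$ and $A<0$ on $Y$. At the end $A<0$ on $X$. Finally, $J\le\max(A,0)$, and $A<0$ implies $U<0$. ∎

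**From now on there are finitely many brake orbits $x_1,\dots,x_r$.** The chords on $x_i$ have actions $ka_i$, $k\ge1$. Put $a_0=\min a_i$.

**Lemma 3.** *For $0<a<a_0$, the inclusion $(N,N\setminus K)\to(\Omega^a,\Omega^-)$ is a homology isomorphism, for any local coefficients on $\Omega$.*

*Proof.* The hypersurface $\{U=0\}$ meets $N$ transversely in $\partial K$. Choose a tubular neighbourhood $\mathcal N\subset\Omega^a$ of $N$ in which $\{U=0\}$ is a union of fibres. By excision, $H_*(\mathcal N\cup\Omega^-,\Omega^-)\cong H_*(N,N\setminus K)$.

The normalized negative gradient flow of $EU$ fixes $N$ and preserves $\Omega^-=\{EU<0\}\cup(N\setminus K)$. By Lemma 1 it carries $\Omega^a$ into $\mathcal N\cup\Omega^-$ in finite time. Applying it to cycles gives surjectivity. Applying it to bounding chains gives injectivity. ∎

Fix an infinite field $\mathbb F$ of characteristic $2$, and define
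$$W_a=H^*(\Omega,\Omega^a;\mathbb F).$$
This is a module over $H^*(K)$, through $\Omega\simeq N\to K$. By Lemma 2, $H_*(\Omega,\Omega^-)=0$ with any local coefficients. Therefore
$$W_{a+C}\to W_a\ \text{ is zero for all }a>0, \tag{1}$$
$$W_a^{*+1}\cong H^*(K,\partial K)\ \text{ as }H^*(K)\text{-modules for }a<a_0 . \tag{2}$$

We use two standard facts of Morse theory [Ch, Chapter I], [GM]. Both have analogues for homology with local coefficients.

* If $[a,b)$ contains no critical value, then $H^*(\Omega^b,\Omega^a)=0$.
* If $c^+$ is slightly larger than $c$, restriction identifies $H^*(\Omega^{c^+},\Omega^c)$ with the sum of the groups $H^*(\Omega^c\cup\{y\},\Omega^c)$ over the chords $y$ of action $c$. Each summand is finite-dimensional and lies in degrees $[\operatorname{ind}y,\overline{\operatorname{ind}}\,y]$. It is one-dimensional if $y$ is nondegenerate.

In particular, $\dim W_a$ is finite and left-continuous in $a$. Also, (1) and (2) force $r\ge1$, which is Bolotin's theorem.

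A *negative disc* at a chord $y$ is a small smooth disc $D$ of smooth paths through $y$, of dimension $\operatorname{ind}y$, on whose tangent space the Hessian is negative definite. For $c=J(y)$ and $u\in W_c^{\operatorname{ind}y}$, let $u(y)\in\mathbb F$ be the value of $u$ on $[D,D\setminus y]$. We say that $u\in W_c$ *vanishes near* a path if it restricts to zero on $(\mathcal U,\mathcal U\cap\Omega^c)$ for some neighbourhood $\mathcal U$ of that path.

**Lemma 4.** *Let $u\in W_c^j$ and $J(y)=c$.*

*(a) If $y$ is not a chord, or if $j\notin[\operatorname{ind}y,\overline{\operatorname{ind}}\,y]$, then $u$ vanishes near $y$.*

*(b) Let $y$ be a chord of index $j$. Then $u(y)$ is independent of $D$. If $u(y)=0$, then $u$ vanishes near $y$. Otherwise, near $y$, the class $u$ is $u(y)$ times the Thom class of a submanifold $\Sigma_y\subset\{J\ge c\}$ tangent to the nonnegative spectral subspace of the Hessian.*

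*Proof.* Near a regular point, $\Omega^c$ is a half-space. Near a chord, the splitting lemma [GM] gives
$$J=c-|z_-|^2+|z_+|^2+g(z_0)$$
on a product of balls $B_-\times B_+\times B_0$, with $B_0$ small compared with $B_-$. Shrinking $z_+$ and pushing $z_-$ outwards identifies the local pair with
$$(B_-,B_-\setminus0)\times(B_0,\{g<0\}).$$
This gives (a). In degree $\operatorname{ind}y$, its cohomology vanishes unless $g\ge0$ on $B_0$. In that case it is generated by the Thom class of $\{z_-=0\}$, to which every negative disc is transverse. ∎

## 3. The cutting product

Write $z_{[s,s']}$ for the restriction of $z$, affinely reparametrized on $[0,1]$. Write $\bar z$ for the reversed path. Let
$$\operatorname{cut}(z,s)=(z_{[0,s]},z_{[s,1]}).$$
If both pieces have $J>0$, the Cauchy–Schwarz inequality gives
$$J(z)\ge J(z_{[0,s]})+J(z_{[s,1]}). \tag{3}$$
Constant paths have $J=0$. So for $a,b>0$, cut is a continuous map of pairs
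$$(\Omega,\Omega^{a+b})\times([0,1],\{0,1\})\to(\Omega,\Omega^a)\times(\Omega,\Omega^b).$$
Define a product $W_a\otimes W_b\to W_{a+b}$, of degree $-1$, by
$$\operatorname{cut}^*(u\times\beta)=(u*\beta)\times e,$$
where $e$ is the fundamental class in $H^1([0,1],\{0,1\})$.

The product is compatible with the maps $W_{a'}\to W_a$, and $\overline{u*\beta}=\bar\beta*\bar u$. Since all evaluation maps $\Omega\to N$ are homotopic,
$$(\alpha u)*\beta=u*(\alpha\beta)\qquad\text{for }\alpha\in H^*(K). \tag{4}$$

**Lemma 5.** *Let $y$ be a chord of action $a+b$. Let $(y_1,y_2)=\operatorname{cut}(y,s_0)$ be its unique cutting into pieces of actions $a$ and $b$. Let $u\in W_a$ and $\beta\in W_b$ be homogeneous, with $\deg(u*\beta)=\operatorname{ind}y$.*

*(a) If $u$ vanishes near $y_1$, or $\beta$ vanishes near $y_2$, then $(u*\beta)(y)=0$.*

*(b) If $y_1,y_2$ are chords, then $\operatorname{ind}y\le\operatorname{ind}y_1+\operatorname{ind}y_2-1$.*

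*(c) If in addition $\deg u=\operatorname{ind}y_1$ and $\deg\beta=\operatorname{ind}y_2$, then $(u*\beta)(y)=u(y_1)\beta(y_2)$.*

*Proof.* Let $D$ be a negative disc at $y$. By (3), the only point of $D\times[0,1]$ sent into $\{J\ge a\}\times\{J\ge b\}$ is $(y,s_0)$. By excision, $(u*\beta)(y)$ can be computed in any neighbourhood of this point. This proves (a).

Suppose $y_1,y_2$ are chords. The map cut is smooth on $D\times(0,1)$. Let $L$ be its differential at $(y,s_0)$. We claim that $L$, followed by projection to the negative spectral subspace of $\operatorname{Hess}(J\oplus J)$, is injective.

If $(\xi,\sigma)$ lies in the kernel of this composition, then (3) gives
$$0\le\operatorname{Hess}(J\oplus J)(L(\xi,\sigma))\le\operatorname{Hess}J(\xi).$$
So $\xi=0$, and $L(0,\sigma)$ lies in the kernel of the Hessian. Its first component is the field $\sigma t\,y_1'(t)/s_0$. Fields in the kernel have zero covariant derivative at the endpoints (see (5) below). But $\nabla_ty_1'(1)$ is a nonzero multiple of $\nabla V\ne0$. Hence $\sigma=0$.

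The claim gives (b). In case (c) the dimensions agree, so the composition is an isomorphism. If $u(y_1)\beta(y_2)=0$, apply (a) and Lemma 4. Otherwise cut meets $\Sigma_{y_1}\times\Sigma_{y_2}$ transversely in one point, and Lemma 4 gives the formula. ∎

## 4. Smith theory for the product

Let $G=\mathbb Z/2$ act on $\Omega$ by reversal. The map $z\mapsto z_{[0,1/2]}$ identifies the fixed set of $(\Omega,\Omega^{2a})$ with $(\Omega,\Omega^a)$. Put $W_a^G=H_G^*(\Omega,\Omega^a)$, a module over $H^*(BG)=\mathbb F[w]$. The Gysin sequence is an exact couple
$$W_a^G\xrightarrow{\,w\,}W_a^G\xrightarrow{\rm res}W_a\xrightarrow{\rm tr}W_a^G .$$
It shows that $W_a^G$ is finitely generated.

**Lemma 6.** *Restriction to the fixed set, $W_{2a}^G\to W_a[w]$, is an isomorphism after inverting $w$. Hence $\dim W_a\le\dim W_{2a}$. If equality holds, then $W_{2a}^G$ is free and surjects onto $W_{2a}$.*

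*Proof.* The cone of the localized restriction map is an equivariant cohomology theory $\mathcal H$. It vanishes on finite-dimensional $G$-manifolds by the localization theorem. It vanishes on $(\Omega,\Omega^-)$, and on $(\Omega^\epsilon,\Omega^-)$ for small $\epsilon$, by Lemmas 2 and 3 applied to these pairs and to their fixed sets. By left continuity, it remains to treat $(\Omega^b,\Omega^\epsilon)$ for a regular value $b$.

For slightly larger $b'$ and $\epsilon'$, the inclusion of this pair in $(\Omega^{b'},\Omega^{\epsilon'})$ is an isomorphism on $\mathcal H$. We show that it is also zero. By Lemma 1, the gradient flow equivariantly deforms $\Omega^b$ into $\Omega^\epsilon\cup X$, where $X=\Omega^b\cap\{E<R\}$ and $R$ is large. By excision it suffices to consider $(X,X\cap\Omega^\epsilon)$.

Divide $[0,1]$ into many equal intervals. On each, replace a growing central part of the path by the shortest geodesic. This homotopy is equivariant, does not increase $E$, and changes $U$ arbitrarily little. So it stays in $(\Omega^{b'},\Omega^{\epsilon'})$. It ends in a pair of finite-dimensional manifolds of broken geodesics, on which $\mathcal H$ vanishes.

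The remaining assertions follow from the Gysin sequence. ∎

Fix $T>0$. Call a level $a$ **$T$-periodic** if there is $u\in W_T$, not necessarily homogeneous, such that $u*:W_a\to W_{a+T}$ is an isomorphism. Such classes $u$ form a Zariski open set.

**Proposition 7.** *If $2a$ and $2a+T$ are $T$-periodic, then so is $a$.*

*Proof.* Since $\mathbb F$ is infinite, a single $u$ works for both levels. By reversal, $\beta\mapsto\beta*\bar u$ is an isomorphism on $W_{2a}$. So
$$\Psi_0:W_{2a}\to W_{2a+2T},\qquad\Psi_0(\beta)=u*(\beta*\bar u),$$
is an isomorphism. We lift it to equivariant cohomology.

Let $G$ act on $\Delta=\{0\le s\le s'\le1\}$ by $(s,s')\mapsto(1-s',1-s)$. Let it act on $\Omega^{\times3}$ by $(z_1,z_2,z_3)\mapsto(z_3,\bar z_2,z_1)$. The map
$$\Gamma(z,s,s')=\big(z_{[0,s]},\ z_{[s,s']},\ \overline{z_{[s',1]}}\big)$$
is equivariant. Two successive cuts parametrize $\Delta$ with degree one. Hence $\Gamma^*(u\times\beta\times u)$ is the cross product of $\Psi_0(\beta)$ with the fundamental class of $(\Delta,\partial\Delta)$.

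The class $u\times u$ on the outer two factors has an equivariant lift $\hat u$. Indeed, write $u=\sum\lambda_iu_i$ with $u_i$ homogeneous and defined over $\mathbb F_2$. Lift $u_i\times u_i$ by Steenrod's external square, and lift $u_i\times u_j+u_j\times u_i$ by transfer.

Let $e_\Delta\in H_G^2(\Delta,\partial\Delta)$ be the Thom class. Define an $\mathbb F[w]$-linear map $\Psi:W_{2a}^G\to W_{2a+2T}^G$ by
$$\Psi(\beta)\cup e_\Delta=\Gamma^*(\hat u\cup\beta),$$
where $\beta$ is placed on the middle factor. By naturality and the projection formula, $(\Psi,\Psi_0)$ is a morphism of the ungraded Gysin couples.

Since $\Psi_0$ is an isomorphism, so is the induced map on every derived page. For large $j$ the modules $w^jW^G$ are free, and the corresponding page is $w^jW^G/w^{j+1}W^G$. So on these free modules $\Psi$ is a square matrix which is invertible modulo $w$. Thus $\Psi$ is an isomorphism over $\mathbb F(w)$.

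Now restrict to fixed sets. The map $\Gamma$ becomes cut, the class $e_\Delta$ becomes $we$, and $\hat u$ becomes some $u'\in W_T[w]$. Therefore
$$w\,\Psi(\beta)|_{\rm fix}=u'*(\beta|_{\rm fix}).$$
By Lemma 6, $u'*:W_a\otimes\mathbb F(w)\to W_{a+T}\otimes\mathbb F(w)$ is an isomorphism. Substitute for $w$ an element of $\mathbb F$ at which its determinant is nonzero. ∎

## 5. Indices of iterates

Let $x$ be a brake orbit, parametrized by $\gamma$ with $\gamma(0)=P$ and least period $2\tau$. Since $\gamma$ retraces itself, a parallel orthonormal frame along it is even and $2\tau$-periodic. In this frame the linearized equation is $\ddot\xi+B\xi=0$, where $B(t)$ is symmetric, even and $2\tau$-periodic. The velocity $v$ is an odd periodic solution. Put
$$Q(\xi)=\int|\dot\xi|^2-\langle B\xi,\xi\rangle .$$
The Hessian of $A$ at $x_P^k$ is the form
$$\mathsf H_k(\xi,\sigma)=Q(\xi)+4\sigma\int\langle\dot\xi,v\rangle+\sigma^2\int|v|^2 \tag{5}$$
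on $H^1([0,k\tau],\mathbb R^n)\oplus\mathbb R$. Here $-\sigma$ is the relative change of the duration.

Since $v$ vanishes at the ends, kernel elements have $\dot\xi=0$ there. The substitution $\eta=\xi+\sigma tv$ identifies the kernel with the space of fields $\eta$ described in §1. So the two notions of degeneracy agree.

**Lemma 8.** *Let $x$ be nondegenerate. There are a subdivision of $[0,\frac12]$ into finitely many closed intervals $I$, and integers $\Lambda_I\ge0$, such that $\mu=\sum\Lambda_I|I|$ is positive and*
$$k\mu+1\ \le\ \operatorname{ind}x_P^k\ \le\ \overline{\operatorname{ind}}\,x_P^k\ \le\ \sum_I\Lambda_I\big(\lfloor k|I|\rfloor+1\big) \tag{6}$$
*for all $k$ and both brake points. Moreover, $\operatorname{ind}x_P^k\ge\operatorname{ind}x_P^1$. The difference $\operatorname{ind}x_P^k-\operatorname{ind}x_{P'}^k$ is zero for odd $k$, and is the same for all even $k$.*

*Proof.* We start from Bott's decomposition [Bt]. Let $H_\theta$ be the space of complex fields with $\zeta(t+2\tau)=e^{2\pi i\theta}\zeta(t)$. Let $\Lambda(\theta)$ be the index of $Q$ on $H_\theta$, integrating over one period. Let $\iota_P$ be the index of $Q$ on $\{\xi\in H^1[0,\tau]:\xi(\tau)=0\}$, which is the even part of $H_{1/2}$. A bar again denotes index plus nullity.

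The form on $H_\theta$ is degenerate only when $e^{2\pi i\theta}$ is a Floquet multiplier. These values of $\theta$ cut $[0,\frac12]$ into the intervals $I$. Let $\Lambda_I$ be the constant value of $\Lambda$ in the interior of $I$. It does not depend on the choice of brake point.

Regard fields on $[0,k\tau]$ as even $2k\tau$-periodic fields, and decompose them into the spaces $H_{j/k}$. Reflection exchanges $H_\theta$ and $H_{-\theta}$, and $\sigma$ couples only to $H_0$. Hence
$$\operatorname{ind}x_P^k=\operatorname{ind}x_P^1+\sum_{0<j<k/2}\Lambda(j/k)+\begin{cases}\iota_P,&k\text{ even},\\0,&k\text{ odd}.\end{cases} \tag{7}$$
The same formula holds with bars. This proves the last two assertions, and shows that $\operatorname{ind}x_P^k/k\to\mu$.

The chord $x_P^{jk}$ consists of $j$ copies of $x_P^k$ or its reverse. So Lemma 5(b) gives $\operatorname{ind}x_P^{jk}-1\le j(\operatorname{ind}x_P^k-1)$. Letting $j\to\infty$ gives the lower bound in (6).

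For the upper bound we prove
$$\overline{\operatorname{ind}}\,x_P^1\le\Lambda(0+),\qquad\bar\Lambda(\theta)\le\Lambda(\theta-)+\Lambda(\theta+),\qquad\bar\iota_P\le\Lambda(\tfrac12-), \tag{8}$$
where $0<\theta<\frac12$. Given (8), formula (7) bounds $\overline{\operatorname{ind}}\,x_P^k$ by $\sum_I\Lambda_I\,\#(I\cap\frac1k\mathbb Z)$, which implies (6). Also $\Lambda(0+)\ge\operatorname{ind}x_P^1\ge1$, so $\mu>0$.

*First inequality.* Let $\xi$ be real, even and $2\tau$-periodic, and let $\sigma\in\mathbb R$. Put $\kappa=\pi\theta/\tau$ and
$$\zeta=e^{i\kappa t}\big(\xi-i\sigma v/\kappa\big)\in H_\theta .$$
Expanding, and using $Q(v)=0$, we get
$$Q(\zeta)=2\mathsf H_1(\xi,\sigma)+\kappa^2\int_{-\tau}^{\tau}|\xi|^2 .$$
These fields are fixed by the antilinear symmetry $\zeta\mapsto\overline{\zeta(-t)}$ of $Q$. So a negative real subspace of them spans a negative complex subspace of the same dimension. For small $\theta$ this gives $\Lambda(\theta)\ge\operatorname{ind}x_P^1$, which equals $\overline{\operatorname{ind}}\,x_P^1$ by nondegeneracy.

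*Second and third inequalities.* For $0<\theta<1$, write $\zeta\in H_\theta$ uniquely as
$$\zeta(\pm t)=\xi_0(t)+e^{\pm\pi i\theta}\xi_1(t),\qquad0\le t\le\tau .$$
The conditions on $\zeta$ become $\xi_0(\tau)=0$ and $\xi_1(0)=0$. With integrals on the right taken over $[0,\tau]$,
$$\tfrac12Q(\zeta)=Q(\xi_0)+Q(\xi_1)+2\cos(\pi\theta)\operatorname{Re}Q(\xi_0,\xi_1).$$
Thus the forms live on one space and depend affinely on $\cos\pi\theta$.

The form at $\theta$ is a convex combination of nondegenerate forms on either side of it. These are positive definite on subspaces of codimensions $\Lambda(\theta-)$ and $\Lambda(\theta+)$. So the form at $\theta$ is positive definite on the intersection, which gives the second inequality. Restricting a nondegenerate form with $\theta$ near $\frac12$ to $\{\xi_1=0\}$ gives the third. ∎

## 6. Periodicity

**Assume now that $x_1,\dots,x_r$ are nondegenerate.** Let $\mu_i$ be given by Lemma 8, and put $\rho_i=\mu_i/a_i$. Enlarge $C$ so that $C\ge\max a_i$.

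Consider the finitely many numbers $\omega=1/(2a_i)$ and $\omega=|I|/a_i$, where $I$ runs over the intervals of $x_i$. Put
$$\|T\|=\max_\omega\operatorname{dist}(\omega T,\mathbb Z).$$
For small $\|T\|$, let $k_i(T)$, $e_I(T)$ and $d_i(T)$ be the integers nearest to $T/a_i$, $|I|T/a_i$ and $\rho_iT$. Then $k_i$ is even and $d_i=\sum_I\Lambda_Ie_I$. The differences $k_ia_i-T$, $k_i|I|-e_I$ and $k_i\mu_i-d_i$ are all $O(\|T\|)$.

If $m<k_i$, then $m|I|<e_I$, so $\lfloor m|I|\rfloor+1\le e_I$. Hence, once $\|T\|$ is less than a small constant $\epsilon_0$, (6) gives the following for the chords of action $ma_i$ on $x_i$:
$$\overline{\operatorname{ind}}\le d_i\ \ (m<k_i),\qquad\operatorname{ind}\ge d_i+1\ \ (m=k_i),\qquad\operatorname{ind}\ge d_i+2\ \ (m>k_i). \tag{9}$$

By (6), the chords on $x_i$ with action in $[T-C,T+C]$ have $\operatorname{ind}$ and $\overline{\operatorname{ind}}$ within a constant $C'$ of $\rho_iT$. Choose $T_0>C$ so that
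$$|\rho_i-\rho_j|\,T_0>2C'+n+10\qquad\text{whenever }\rho_i\ne\rho_j. \tag{10}$$

Call $T$ **good** if $T\ge T_0$, $\|T\|<\epsilon_0$, and $T\le k_ia_i$ for all $i$. For good $T$, we have $ma_i\ge T$ exactly when $m\ge k_i$. We need two elementary facts.

* For each $\epsilon>0$, every sufficiently long interval of positive numbers contains a good $T$ with $\|T\|<\epsilon$. Indeed, the return times of a linear flow on a torus to a neighbourhood of the identity have bounded gaps. Take such a time and replace it by $\min_ik_ia_i$.
* If $S,T$ are good and $\|S\|+\|T\|<\epsilon_0$, then $S+T$ is good, and the $k_i$ and $d_i$ add.

Let $\mathcal B$ be the set of the $2r$ brake points. For $P$ on $x_i$, let $y_P(T)$ be the chord of action $c_P=k_ia_i$ starting at $P$. Since $k_i$ is even, it also ends at $P$. Put $d_P=d_i$. Call $y_P(T)$ *minimal* if its index is $d_P+1$.

Filter $W_T$ by the images of the spaces $W_c$, $c\ge T$. The associated graded space $\operatorname{gr}W_T$ is graded by level $c$ and by cohomological degree. The product respects these filtrations.

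**Lemma 9.** *Let $T$ be good.*

*(a) $W_T$ is concentrated in the degrees $d_i+1$, and $H^{>0}(K)$ acts on it by zero.*

*(b) There is an injective linear map $\ell:\operatorname{gr}W_T\to\mathbb F^{\mathcal B}$.*

*(c) If $S$ is good and $\|S\|+\|T\|<\epsilon_0$, then $\ell(u*\beta)=\ell(u)\ell(\beta)$, coordinatewise, for $u\in\operatorname{gr}W_T$ and $\beta\in\operatorname{gr}W_S$.*

*Proof.* (a) By (1), $W_T^q$ injects into $H^q(\Omega^{T+C},\Omega^T)$ and is a quotient of $H^{q-1}(\Omega^T,\Omega^{T-C})$. Suppose it is nonzero. Then a chord on some $x_i$ contributes to the first group, and a chord on some $x_j$ contributes to the second. By (10), $\rho_i=\rho_j$, so $d_i=d_j$. By (9), $q\ge d_i+1$ and $q-1\le d_i$. This proves the first assertion. Distinct values of $d_i$ differ by more than $n$, which gives the second.

(b) Let $d$ be one of the $d_i$, and let $T\le c\le T+C$. By (9) and (10), $H^d(\Omega^c,\Omega^T)=0$. So $W_c^{d+1}\to W_T^{d+1}$ is injective. For $u\in W_c^{d+1}$ put
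$$\ell_P(u)=\begin{cases}u(y_P),&\text{if }(c_P,d_P)=(c,d)\text{ and }y_P\text{ is minimal},\\0,&\text{otherwise}.\end{cases}$$
This vanishes on classes coming from higher levels, so it defines $\ell$ on $\operatorname{gr}W_T$. Lemma 4, (9) and (10) give:

$(*)$ $u$ vanishes near every path of level $c$, except those $y_P$ with $\ell_P(u)\ne0$.

If $\ell(u)=0$, then $u$ restricts to zero in $H^*(\Omega^{c^+},\Omega^c)$, and so it comes from $W_{c^+}$. Different pairs $(c,d)$ use disjoint sets of coordinates. Hence $\ell$ is injective.

(c) We may assume that $u$ and $\beta$ are homogeneous in both gradings. Suppose $\ell_P(u)\ell_P(\beta)\neq0$. Then $y_P(T)$ and $y_P(S)$ are minimal. Their concatenation $y_P(S+T)$ is minimal by Lemma 5(b) and (9), and Lemma 5(c) gives the formula.

Suppose instead that $\ell_P(u)\ell_P(\beta)=0$. Then $\ell_P(u*\beta)$ is zero by definition, or it equals $(u*\beta)(y_P(S+T))$. In the latter case, the first piece of this chord starts at $P$ and the second ends at $P$. By $(*)$, one of the two classes vanishes near its piece. So the value is zero by Lemma 5(a). ∎

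**Proposition 10.** *The number $M=\sup_b\dim W_b$ is finite. There are a good $T$ and a $T$-periodic level $a<a_0$ such that $\dim W_a=M$ and $k_i(T)a_i<T+a$ for all $i$.*

*Proof.* For any $b$, the dimension is constant on some interval $(b-\epsilon,b]$. After multiplication by a large power of $2$, this interval contains a good time. Lemmas 6 and 9(b) give $\dim W_b\le2r$.

Taking $b$ with $\dim W_b=M$, Lemma 6 shows that the dimension equals $M$ on arbitrarily long intervals. So there are good times $T_l$ with $\|T_l\|\to0$ such that the dimension is $M$ throughout $[T_l,T_l+a_0]$.

For good $T$, let $\operatorname{supp}T$ be the set of $P\in\mathcal B$ for which $\ell_P$ is not identically zero on $\operatorname{gr}W_T$. After passing to a subsequence, all the $T_l$ have the same support.

*Claim.* Let $S,T$ be good, with the same support, $\|S\|+\|T\|<\epsilon_0$ and $\dim W_S=M$. Then $S$ is $T$-periodic, $\dim W_{S+T}=M$, and $S+T$ has that same support.

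To prove the claim, choose $u_0\in\operatorname{gr}W_T$ with $\ell_P(u_0)\ne0$ for all $P$ in the support. By Lemma 9, $u_0*:\operatorname{gr}W_S\to\operatorname{gr}W_{S+T}$ is injective. It is bijective because $M$ is maximal. The assertions on dimension and support follow.

Now choose bases adapted to the three filtrations. Give each coordinate of $u\in W_T$ the level of its basis vector as weight. Every monomial of the polynomial $\det(u*:W_S\to W_{S+T})$ has weight at most the sum of the target levels minus the sum of the source levels. The part of exactly that weight is the corresponding determinant for the graded product, which is nonzero at $u_0$. So the polynomial is nonzero, and the claim is proved.

Fix $S$ among the $T_l$ with $\|S\|<\epsilon_0/2$. Choose $m$ with $a:=S/2^m<a_0$. Then choose $T$ among the $T_l$, with $\|T\|$ so small that $2^m\|T\|<\epsilon_0/2$ and $k_i(T)a_i<T+a$.

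Repeated use of the claim shows that the levels
$$2^pa+jT,\qquad0\le j<2^p,$$
are $T$-periodic for $p=m$. Proposition 7 takes this statement from $p$ to $p-1$. Hence $a$ is $T$-periodic, and $\dim W_a=\dim W_{a+T}=M$. ∎

## 7. Proofs of the theorems

### Proof of Theorem A

Suppose that there are finitely many brake orbits, all nondegenerate. We show that $K$ is contractible.

Take $a$ and $T$ from Proposition 10, and choose $u\in W_T$ such that $u*$ is injective on $W_a$. For $\alpha\in H^{>0}(K)$ and $\beta\in W_a$, (4) and Lemma 9(a) give
$$u*(\alpha\beta)=(\alpha u)*\beta=0 .$$
By (2), $\alpha$ annihilates $H^*(K,\partial K)$. Lefschetz duality then gives $\alpha=0$. Thus $K$ is $\mathbb F$-acyclic and $M=1$. By Lemma 6,
$$\dim W_b=1\qquad\text{for all }b>0. \tag{11}$$

Let $\beta_b$ generate $W_b$, and let $\delta(b)$ be its degree. By (2), $\delta(b)=n+1$ for $b<a_0$. By Lemma 6, $\beta_{2b}$ lifts to a generator $\hat\beta_{2b}$ of $W_{2b}^G$, and
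$$\hat\beta_{2b}|_{\rm fix}=\lambda\,w^{\delta(2b)-\delta(b)}\beta_b,\qquad\lambda\ne0 . \tag{12}$$
In particular $\delta(2b)\ge\delta(b)$. Hence $\delta\ge n+1$ everywhere.

For a critical value $c$, consider the exact sequence
$$W^*_{c^+}\to W^*_c\to H^*(\Omega^{c^+},\Omega^c)\to W_{c^+}^{*+1}. \tag{13}$$
By (11), the third term has dimension at most $2$. If the dimension is $2$, then $W_c$ injects into it, and its two degrees are $\delta(c)$ and $\delta(c^+)-1$.

For $c=a_i$, the two nondegenerate chords of this action on $x_i$ already contribute dimension $2$. They are reverses of each other, so both have index $\delta(a_i)\ge n+1$. By Lemma 8, every chord has index at least $n+1$.

Therefore $H_j(\Omega,\Omega^a;\mathcal L)=0$ for $j\le n$ and every local system of abelian groups $\mathcal L$. Every local system on $K$ extends to $\Omega$. So Lemmas 2 and 3 give $H_j(K,\partial K;\mathcal L)=0$ for $j<n$. By duality, $H^j(K;\mathcal L)=0$ for all $j>0$ and all $\mathcal L$.

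The case $j=1$ shows that $\pi_1K$ has cohomological dimension zero, so it is trivial. Thus $K$ is simply connected and acyclic, hence contractible. ∎

### Proof of Theorem B

Now all chords are nondegenerate. By (13), each critical level contains exactly two chords, $x_P^k$ and $x_{P'}^k$, on a single orbit $x=x_i$. In particular,
$$a_i/a_j\notin\mathbb Q\qquad(i\ne j). \tag{14}$$
The two indices are $\delta(c)$ and $\delta(c^+)-1$, in some order. We claim that, for $c=ka_i$,
$$\delta(c^+)-\delta(c)=\begin{cases}1,&k\text{ odd},\\1-h(x_i),&k\text{ even}.\end{cases} \tag{15}$$

This is clear from Lemma 8 if $k$ is odd or $h(x_i)=0$. Otherwise, let $P$ be the brake point whose even iterates have the larger index. It suffices to show, for every $k$, that $\beta_{ka_i}$ has degree $\operatorname{ind}x_P^k$ and is nonzero on a negative disc at $x_P^k$.

By (13), it has this property for one of the two chords. For odd $k$, reversal exchanges the chords and preserves the line $W_{ka_i}$, so it has the property for both.

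Assume the statement for $k$. Choose a $G$-invariant negative disc $D$ at $x_P^{2k}$. Its fixed set is a negative disc at $x_P^k$. By (12), $\hat\beta_{2ka_i}$ restricts nontrivially to $H_G^*(D,D\setminus x_P^{2k})$. This group vanishes below degree $\dim D$. Hence
$$\delta(2ka_i)\ge\operatorname{ind}x_P^{2k}>\operatorname{ind}x_{P'}^{2k}.$$
So the chord that detects $\beta_{2ka_i}$ is $x_P^{2k}$. This proves the statement for $2k$, and (15) follows.

Take $a$ and $T$ from Proposition 10. The product $W_T\otimes W_a\to W_{T+a}$ is nonzero, so
$$\delta(T+a)-\delta(T)=\delta(a)-1=n .$$
The critical values in $[T,T+a)$ are exactly the $r$ numbers $k_i(T)a_i$, and each $k_i(T)$ is even. Summing (15) gives $n=\sum_i(1-h(x_i))$, which is the required formula.

We record one more consequence. Since $\delta(ka_i)$ is the index of a $k$-fold chord on $x_i$, (15) gives
$$\mu_i/a_i=\lim_{b\to\infty}\delta(b)/b\qquad\text{for every }i. \tag{16}$$

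It remains to show that $h(x)=0$ if $x$ has no negative real Floquet multiplier. By (7), $h(x)=|\iota_P-\iota_{P'}|$. Replace $B$ by $B+\epsilon\,\mathrm{Id}$ for a suitable small $\epsilon$, so that no nonzero solution vanishes at both $0$ and $\tau$. This preserves the hypothesis. It also preserves $\iota_P$ and $\iota_{P'}$, since $-1$ is not a multiplier.

On solutions with end values $p$ and $q$, write
$$Q=\langle Xp,p\rangle+2\langle Yp,q\rangle+\langle Zq,q\rangle .$$
The matrices $X,Y,Z$ are invertible, and $h(x)=|\operatorname{ind}X-\operatorname{ind}Z|$. Matching derivatives at the multiples of $\tau$ shows that $\lambda$ is a multiplier exactly when
$$X-\frac{(1+\lambda)^2}{4\lambda}\,Y^{\top}Z^{-1}Y$$
is singular. So $X+sY^{\top}Z^{-1}Y$ is invertible for all $s\ge0$. Hence $\operatorname{ind}X=\operatorname{ind}Z$. ∎

### Proof of Theorem C

By Bernard [Be, Theorem 1], there is a residual set $\mathcal R\subset C^\infty(N)$ of potentials for which the zero energy level is regular and all its periodic orbits, including iterates, are nondegenerate.

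Let $\mathcal O_m$ be the set of potentials for which $0$ is a regular value and each well contains at least $m$ nondegenerate brake orbits. This set is open, and it suffices to prove that it is dense. There are finitely many wells, so we may treat them one at a time.

Let $V\in\mathcal R$ have a well with finitely many brake orbits. By Theorem B, it contains at least two, $x_1$ and $x_2$. By (14) and (16), $\mu_1/\mu_2$ is irrational. So we may assume that $\mu_1=\int_0^{1/2}\Lambda$ is irrational. Then $\Lambda(\theta_0-)\ne\Lambda(\theta_0+)$ for some $\theta_0\in(0,\frac12)$.

Near one of its brake points, $x_1$ is an embedded arc disjoint from $x_2$. Let $f\ge0$ be the squared distance to this arc, multiplied by a cutoff near an interior point of the arc. Replace $V$ by $V+sf$, with $s>0$ small. The orbits $x_1,x_2$ persist and remain nondegenerate, and $a_1,a_2,\mu_2$ are unchanged.

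The form $Q$ of $x_1$ decreases. It decreases strictly on each nonzero $\zeta$ in its kernel on $H_{\theta_0}$. Otherwise $\zeta=\phi v$ on an interval. The Wronskian of $\zeta$ and $v$ vanishes, because $e^{2\pi i\theta_0}\ne1$. So $\phi$ would be constant and $\zeta$ would be $2\tau$-periodic, a contradiction.

Thus $\Lambda$ does not decrease anywhere, and near $\theta_0$ it becomes at least the old value $\bar\Lambda(\theta_0)$. This is a strict increase on at least one side of $\theta_0$. Hence $\mu_1/a_1>\mu_2/a_2$ for $V+sf$.

The two orbits persist under further small perturbations. Their actions vary continuously, and so do the numbers $\mu_i$, by dominated convergence. So the strict inequality holds for nearby potentials in $\mathcal R$. For these potentials (16) fails, and therefore the well contains infinitely many brake orbits. ∎
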